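\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}\newcommand{\core}{\mathfrak c}
\newcommand{\oX}{\overline X}\newcommand{\oD}{\overline D}
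\newcommand{\msh}{\mu\mathrm{sh}}\newcommand{\tw}{\mu\mathrm{sh}^{\mathbf c}}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\Fun}{Fun}

\title{Mirror symmetry for compactified cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gammage and Le proved homological mirror symmetry for the interior of a truncated Gross--Hacking--Keel toric model. We prove it for the whole log Calabi--Yau pair, in every dimension. Given a blowup of a toric variety along transverse binomial hypersurfaces in its boundary, we construct a stopped Weinstein manifold and identify microlocal sheaves on its skeleton with sheaves on the blowup. The blowup may be projective, and no condition on a quiver is needed. For the standard blowup parameters we obtain an equivalence with the partially wrapped Fukaya category.
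\end{abstract}

\maketitle

\section{Introduction}

Gross, Hacking and Keel \cite{GHK} attach a log Calabi--Yau pair $(X,D)$ to a cluster seed. They blow up a toric variety along binomial hypersurfaces $\{z^\chi=c\}$ of its boundary divisors, and take for $D$ the strict transform of the toric boundary. The interior $U=X\setminus D$ agrees with the cluster variety outside codimension two. The seed prescribes only some rays of the fan, and the rest can be chosen to make $X$ projective.

Gammage and Le \cite{GL} treated the interior $U$ when the fan consists of rays alone. They attach one handle to $T^*T^n$ for each blowup, and show that the resulting Weinstein manifold $U^\vee$ satisfies $\cW(U^\vee)\cong\Coh(U)$. They left open the construction of a mirror to $X$ itself, which for surfaces is due to Hacking and Keating \cite{HK}. Recent work \cite{Hl,HS1,HS2} removes the truncation for large classes of cluster varieties, but does not reach the projective models.

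In this paper we construct a mirror to the pair $(X,D)$ in arbitrary dimension. The fan may have cones of any dimension, centres may meet, a divisor may contain several centres, and the centres need not come from a skew-symmetrizable matrix.

\subsection{Mirror construction and plan of the paper}
Suppose a toric divisor contains $d-1$ centres. We replace the corresponding Legendrian in the toric mirror by $d$ parallel copies, attach handles along $d-1$ of them, and keep the last as a stop. Where $k$ centres meet, we attach a further handle with core $D^{2k}\times T^{n-2k}$. This gives a Weinstein manifold $W$ with a singular Legendrian stop $\Lambda$. Our main result, stated fully as Theorem~\ref{thm:main}, is the following.

\begin{Theorem*}
Let $(X,D)$ have a binomial toric model (Definition~\ref{def:model}) with centres $\{z^{\chi_v}=c_v\}$. Suppose that all $c_v=1$, or that all $c_v=\pm1$ and centres in different divisors are disjoint. Then
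\[
\Coh(X)\cong\cW(W,\Lambda),\qquad \Coh(X\setminus D)\cong\cW(W),\qquad \Coh(D)\cong\msh(\Lambda)^\omega .
\]
For arbitrary $c_v\in\CC^\times$, the three equivalences hold with microlocal sheaves twisted by a $\CC^\times$-gerbe on the symplectic side.
\end{Theorem*}

Every truncated cluster variety treated in \cite{GL} has a projective compactification to which the theorem applies, with $W=U^\vee$. The theorem also applies to the total space of the family in which the $c_v$ vary, and there it needs no hypothesis on how the centres meet (Corollary~\ref{cor:seeds}).

Section~\ref{sec:B} describes the pairs $(X,D)$, and Section~\ref{sec:bg} states the results we use from microlocal sheaf theory. In Section~\ref{sec:mirror} we construct $W$ from explicit real analytic charts. We then present both categories as limits over the same poset, and identify the two diagrams. On the algebraic side, the parallel Legendrians correspond to a root stack.

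\subsection{Relation to earlier work}
Hacking and Keating \cite{HK} prove the three equivalences above for log Calabi--Yau surfaces with their distinguished complex structure. For $n=2$ our theorem recovers them, with our model of the mirror, for pairs having a toric model. Their result is stronger in that dimension: it produces a Lefschetz fibration, and allows pairs that acquire a toric model only after corner blowups. The use of handles as mirrors to blowups comes from \cite{STW,GL}, and stacky fans are used for parallel handles in \cite{GL,BHOS}. Orlov's blowup formula is used to prove mirror theorems in \cite{GL,AS,FSZ}.

The closest result in higher dimensions is Hlavinka's \cite{Hl}. She proves mirror symmetry for \emph{cluster models}, a class of quasi-affine varieties defined by really full rank quivers, which includes the acyclic cluster varieties of such quivers. Her skeleta, which she credits in part to work of Shen, Sun, Weng and Zhou, already contain the higher handles. In a cluster model the strict transform of every blown-up divisor is deleted, so these varieties are among the open subsets $X'$ in Theorem~\ref{thm:main}. She states the expectation that mirror symmetry extends to toric models that are not quasi-affine. We prove this for binomial toric models, keeping the strict transforms.

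Hu and Shende \cite{HS1,HS2} treat full rank affine cluster varieties with sink-recurrent or sub-peelable seeds, and show that the mirror is the dual cluster variety. Their theorems and ours do not imply each other. They too use a rigidity argument to match diagrams of categories.

\subsection{Future questions}
Ideally, every log Calabi--Yau pair with a toric model would be mirror to a Lefschetz fibration. We fall short of this in three ways. We treat only binomial centres, rather than the general hypersurfaces of \cite{AG}. We describe the stop as a Legendrian, and do not construct a Weinstein thickening of it or a fibration. Finally, for general $c_v$ our result concerns microlocal sheaves. Passing to Floer theory would require the comparison theorem of \cite{GPS3} in the presence of a B-field.

\subsection*{Notation}
We fix dual lattices $M,N$ of rank $n$, and put $T=M_\RR/M$, so that $T^*T=T\times N_\RR$ has coordinates $(\theta,p)$. The character of $N_{\CC^\times}$ given by $m\in M$ is $z^m$. The relative interior of a cone $\sigma$ is $\sigma^\circ$.

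\subsection*{Categorical conventions}
Categories are stable and $\CC$-linear, and functors and limits are derived. We write $(-)^\omega$ for compact objects and take $\cW$ to be split-closed. Our stacks are separated Deligne--Mumford quotient stacks of finite type over $\CC$, hence perfect. By \cite{BFN}, $\QCoh$ takes their fibre products to tensor products, $\QCoh(S')$ is dualizable over $\QCoh(S)$ for any map $S'\to S$, and continuous functors $\QCoh(S)\to\QCoh(S')$ are the same as kernels in $\QCoh(S\times S')$.

\section{Log Calabi--Yau pairs from non-toric blowups}\label{sec:B}

\subsection{Binomial toric models}
Let $\Sigma$ be a simplicial fan in $N_\RR$ whose toric variety is quasi-projective, and choose a nonzero lattice vector $\psi_\rho$ on each ray $\rho$. This defines a smooth toric stack $\oX$ with boundary divisors $\oD_\rho$. It is a variety if $\Sigma$ is smooth and the $\psi_\rho$ are primitive.

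A \emph{centre} $v$ consists of a ray $\rho$, a nonzero $\chi_v\in M\cap\psi_\rho^\perp$, and a number $c_v\in\CC^\times$. Let $H_v\subset\oD_\rho$ be the closure of the locus $z^{\chi_v}=c_v$ in the open orbit of $\oD_\rho$. Fix a finite list of centres, with repetitions allowed. Label those over $\rho$ as $(\rho,1),\dots,(\rho,d_\rho-1)$, and adjoin a symbol $(\rho,d_\rho)$, called the \emph{boundary vertex}. We call all the pairs $v=(\rho,j)$ \emph{vertices} and write $\psi_v=\psi_\rho$.

A \emph{face} is a set $\tau$ of vertices whose rays are distinct and span a cone $\sigma_\tau\in\Sigma$. A face $I$ consisting of centres is \emph{active} if $\bigcap_{v\in I}H_v\neq\emptyset$. The empty face is active. We write $\chi_I^\perp=\bigcap_{v\in I}\chi_v^\perp$.

\begin{Definition}\label{def:model}
These data form a \emph{binomial toric model} if:
\begin{itemize}
\item[(T1)] for each centre $v$, the function $\chi_v$ does not change sign on any cone containing $\psi_v$;
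\item[(T2)] for each active $I$, the $\chi_v$ with $v\in I$ form part of a basis of $M$.
\end{itemize}
\end{Definition}

By (T1), $z^{\chi_v}$ is a morphism $\oD_\rho\to\PP^1$ and $H_v$ is a fibre. Thus $H_v$ meets only orbits of cones contained in $\chi_v^\perp$. In particular $\sigma_I\subset\chi_I^\perp$ for active $I$. By (T2), centres in distinct divisors meet transversally.

\begin{Construction}
Let $X_\rho\to\oX$ be obtained by blowing up $H_{(\rho,1)},\dots,H_{(\rho,d_\rho-1)}$ in turn. Each is regarded as lying in the current strict transform of $\oD_\rho$, which is isomorphic to $\oD_\rho$. Let $X$ be the fibre product of all the $X_\rho$ over $\oX$, and let $D_\rho\subset X$ be the preimage of the strict transform of $\oD_\rho$. Put $D=\sum D_\rho$ and $D_\sigma=\bigcap_{\rho\subset\sigma}D_\rho$, so that $D_0=X$.
\end{Construction}

\begin{Lemma}\label{lem:smooth}
The stack $X$ is smooth and $D$ is a normal crossings anticanonical divisor. The fibre products defining $X$ and the $D_\sigma$ agree with the derived fibre products.
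\end{Lemma}

\begin{proof}
Near a point of the orbit of $\sigma$, the stack $\oX$ has an \'etale chart which is an affine space, with coordinates $x_\rho$ for $\rho\subset\sigma$, times a torus. A centre through the point has equations $x_\rho=f_v=0$, where $f_v=z^{\chi_v}-c_v$ is a function on the torus. Hence $X_\rho$ is covered by charts of two kinds. In the first, $x_\rho$ is replaced by two coordinates subject to $x'_\rho y_\rho=f_v$, and the strict transform is absent. In the second, $x_\rho$ is replaced by a free coordinate $x'_\rho$ which cuts out the strict transform.

So a chart of $X$ is defined by equations $x'_\rho y_\rho=f_v$ indexed by an active face. The $df_v$ are independent by (T2). Therefore $X$ and the $D_\sigma$ are smooth of the expected dimension, which also gives the assertion on derived fibre products. Finally, $K_{X_\rho/\oX}$ is the total transform of $\oD_\rho$ minus its strict transform. Summing over $\rho$ gives $K_X+D=0$.
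\end{proof}

The same charts show that $X$ is the iterated blowup of $\oX$ along the strict transforms of the centres, with the rays taken in any order.

\begin{Proposition}\label{prop:exist}
\textup{(a)} Given any rays and centres with primitive $\chi_v$, there is a projective fan containing these rays which gives a binomial toric model, in which centres over different rays are disjoint. Its interior $X\setminus D$ is the same as for the fan consisting of the given rays.

\textup{(b)} Suppose only that \textup{(T1)} holds. Enlarge $M$ by a basis vector $e_v$ for each centre, and replace $(\chi_v,c_v)$ by $(\chi_v-e_v,1)$. The result is a binomial toric model, namely the total space of the family of blowups with varying parameters $c_v=z^{e_v}$.
\end{Proposition}

\begin{proof}
(a) Take an essential rational hyperplane arrangement which contains the $\chi_v^\perp$ and has the given rays among its rays. The barycentric subdivision of its fan is projective and simplicial, and satisfies (T1). None of its cones contains two of the given rays, so active faces have at most one element and (T2) holds. The other rays carry no centres, so the full preimages of their divisors lie in $D$.

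(b) The vectors $\chi_v-e_v$ form part of a basis of the enlarged lattice.
\end{proof}

\begin{Example}
In $(\PP^1)^3$, take the six disjoint lines $\{z_i\in\{0,\infty\},\ z_{i+1}=1\}$, for $i\in\ZZ/3$. They form a binomial toric model. The blowup is a projective threefold with no vector fields, so it is not toric. The matrix $\langle\chi_v,\psi_w\rangle$ is not skew-symmetrizable.
\end{Example}

\subsection{Root stacks}\label{sec:root}
Let $\pi\colon Y_\rho\to\oX$ be the $d_\rho$-th root stack along $\oD_\rho$. Its root divisor $\cD_\rho$ is a $\mu_{d_\rho}$-gerbe over $\oD_\rho$. For $v=(\rho,j)$ define
\[
\phi_v\colon\QCoh(Y_\rho)\to\QCoh(\oD_\rho),\qquad
\phi_v(F)=\pi_*\bigl(F(-(d_\rho-j)\cD_\rho)|_{\cD_\rho}\bigr).
\]
These are the weight components of restriction to $\cD_\rho$. The fibre product $Y$ of all the $Y_\rho$ is the toric stack with generators $d_\rho\psi_\rho$.

For each ray, let $P_\rho$ be the poset with an element $o$, an element $v$ for each vertex over $\rho$, an element $\hat v$ for each centre over $\rho$, and arrows $o\to v\leftarrow\hat v$. Consider the diagram of $\QCoh(\oX)$-modules on $P_\rho$ given by
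\begin{equation}\label{eq:oneray}
\QCoh(Y_\rho)\xrightarrow{\ \phi_v\ }\QCoh(\oD_\rho)\xleftarrow{\ \text{pushforward}\ }\QCoh(H_v).
\end{equation}
Let $\cB$ be the tensor product of these diagrams over $\QCoh(\oX)$, indexed by $P=\prod_\rho P_\rho$.

An element of $P$ is a pair $(\tau,J)$, where $\tau$ is a set of vertices with distinct rays and $J\subset\tau$ is a set of centres. There is an arrow $(\tau,J)\to(\tau',J')$ when $\tau\subset\tau'$ and $J\supset J'$. We have $\cB_{\tau,J}=\QCoh(Y_{\tau,J})$. Here $Y_{\tau,J}$ is the fibre product of the $H_v$ for $v\in J$, the divisors $\oD_\rho$ of the remaining vertices of $\tau$, and the $Y_\rho$ for all other rays. By transversality it is a smooth stack, possibly empty. We write $\phi_\tau\colon\QCoh(Y)\to\QCoh(Y_{\tau,\emptyset})$ for the arrow from $(\emptyset,\emptyset)$.

\section{Symplectic geometry background}\label{sec:bg}

\subsection{Microlocal sheaves and Fukaya categories}
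An exact symplectic manifold $W$ with a stable polarization carries a sheaf of categories $\msh$ \cite{NS}. For a closed subanalytic conic Lagrangian $\LL$, the objects supported on $\LL$ form a constructible subsheaf $\msh_\LL$ of presentable categories with continuous restriction functors. We use the following properties \cite{NS,Jin}.
\begin{itemize}
\item[(M1)] On $T^*Q$ with the fibre polarization, $\msh$ is the Kashiwara--Schapira sheaf. In general $\msh_\LL$ is unchanged by adding to the Liouville form the differential of a function vanishing on $\LL$.
\item[(M2)] On $W\times T^*Q$ with the product polarization, $\msh_{\LL\times Q}$ is the pullback of $\msh_\LL$.
\item[(M3)] Changing the stable polarization by a map $W\to U/O$ twists $\msh$ through a map $U/O\to B\mathrm{Pic}(\CC)$. On $\pi_2$ this map is the inclusion $\{\pm1\}\subset\CC^\times$.
\end{itemize}
The \emph{relative core} of a stop $\Lambda\subset\partial_\infty W$ is the union $\LL$ of the core $\core$ of $W$ with the cone on $\Lambda$. We write $\msh(\Lambda)$ for $\msh_\LL(W\setminus\core)$.

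\begin{Theorem}[{\cite[Theorem 1.4]{GPS3}}]\label{thm:gps}
Let $W$ be a real analytic, stably polarized Weinstein manifold, and let $\Lambda$ be a stop whose relative core $\LL$ is subanalytic and isotropic. Then $\cW(W,\Lambda)^{\mathrm{op}}\cong\msh_\LL(W)^\omega$.
\end{Theorem}

The equivalence takes linking disks to corepresentatives of microstalks. Stop removal is the quotient by linking disks \cite{GPS2}, so it corresponds to the left adjoint of $\msh_{\LL'}(W)\subset\msh_\LL(W)$, where $\LL'$ is the smaller relative core.

\subsection{Toric mirror symmetry}
For a vertex $v=(\rho,j)$ and a face $\tau$, put
\[
\theta_v=\langle\theta,\psi_\rho\rangle+j/d_\rho\in\RR/\ZZ,\qquad
T_\tau=\{\theta_v=0\text{ for }v\in\tau\},\qquad L_\tau=T_\tau\times\sigma_\tau^\circ .
\]
The disjoint union $\LL_Y$ of the $L_\tau$ is the usual skeleton of the toric stack $Y$. The \emph{star} $\St(\tau)=\bigcup_{\tau'\supset\tau}L_{\tau'}$ is open in $\LL_Y$. Writing $p=\sum_{v\in\tau}\ell_v\psi_v$ on $L_\tau$, and setting $\ell_v=0$ for $v\notin\tau$, defines continuous functions $\ell_v$ on $\LL_Y$.

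\begin{Theorem}[{\cite{Ku}, \cite[Section 7.2]{GS}}]\label{thm:ccc}
There is an equivalence $\Sh_{\LL_Y}(T)\cong\QCoh(Y)$. Local systems correspond to sheaves pushed forward from the open torus, and on them monodromy along $m\in M$ is multiplication by $z^m$. For each face $\tau$ there is an equivalence $\msh_{\LL_Y}(\St(\tau))\cong\QCoh(Y_{\tau,\emptyset})$ under which restriction to $\St(\tau)$ is isomorphic to $\phi_\tau$.
\end{Theorem}

The references use $-\LL_Y$. We have composed with inversion on $T$, and fixed the direction of monodromy to make the second sentence true. The references treat all faces over a cone $\sigma$ together, and match their stars with the gerbe $\bigcap_{\rho\subset\sigma}\cD_\rho$. To separate the faces, note that $\cO(\sum a_\rho\cD_\rho)$ corresponds to a polytope sheaf whose microsupport over $\sigma^\circ$ lies on $\langle\theta,d_\rho\psi_\rho\rangle=a_\rho$. So the face $\{(\rho,j_\rho)\}$ corresponds to the weight summand with $a_\rho\equiv d_\rho-j_\rho \pmod{d_\rho}$, as stated.

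\section{The mirror construction}\label{sec:mirror}

\subsection{Weinstein handle attachment}
We obtain $W$ by adding strata to $T^*T$, leaving the Liouville form $\lambda=\langle d\theta,p\rangle$ unchanged.

Let $I$ be active. The torus $G_I=(\RR/\ZZ)^I$ acts on $T$ by translations through the $\chi_v$. The action is free by (T2), and preserves $T_I$ because $\sigma_I\subset\chi_I^\perp$. Let
\[
Q_I=T_I\times^{G_I}\CC^I,\qquad \overline T_I=T_I/G_I,
\]
and write $q_v$ for the fibre coordinates of $Q_I\to\overline T_I$. A splitting of $G_I\subset T$ identifies $Q_I$ with $\overline T_I\times\CC^I$.

The locus where all $q_v\neq0$ is $T_I\times\RR_{>0}^I$, with coordinates $\bar\theta$ and $t_v=|q_v|^{-2}$. Let $\bar p\in N_\RR/\RR\sigma_I$ and $\eta_v$ be the dual momenta. If $\epsilon_v$ is the momentum of the Euler vector field of $q_v$, then
\begin{equation}\label{eq:eta}
t_v\eta_v=-\tfrac12\epsilon_v,\qquad \eta_v=-\tfrac12|q_v|^2\epsilon_v .
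\end{equation}
These functions extend analytically to $T^*Q_I$. So does $\bar p$, which is the moment map for translations of $T_I$.

\begin{Construction}\label{con:W}
Choose $m=(m_v)_{v\in I}$ in $M_\RR$ with $\langle m_v,\psi_w\rangle=\delta_{vw}$. Let $\cU_I\subset T^*Q_I$ be the open set where all $|\eta_v|<\frac12$. Embed the part of $\cU_I$ where all $q_v\ne0$ into $T^*T$ by
\begin{equation}\label{eq:glue}
\theta=\bar\theta-\sum_{v\in I}\eta_vm_v,\qquad p\equiv\bar p \pmod{\RR\sigma_I},\qquad \langle m_v,p\rangle=t_v .
\end{equation}
Then $\theta_v=-\eta_v$, and $\lambda$ pulls back to
\[
\lambda_{\mathrm{can}}-d\sum t_v\eta_v=\lambda_{\mathrm{can}}+\tfrac12\sum d\epsilon_v,
\]
which is analytic on all of $\cU_I$.

Let $W_I^\circ=\{q_v=0\text{ for all }v\in I\}\subset\cU_I$, so that $W_\emptyset^\circ=T^*T$. As a set,
\[
W=\bigsqcup_{I\text{ active}}W_I^\circ .
\]
For $J\subset I$, apply \eqref{eq:glue} only in the directions $I\setminus J$, with $T_J$ in place of $T$. This map is $G_J$-equivariant and preserves the moment map. It therefore induces an open embedding $\iota^m_{I,J}$ of $\{q_w\neq0\text{ for }w\in I\setminus J\}\subset\cU_I$ into $\cU_J$. The restrictions of the $\iota^m_{I,J}$ to $\{q_v=0\text{ for }v\in J\}$ together give an injection $\cU_I\to W$. These injections, for all $I$ and $m$, are our charts.
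\end{Construction}

We write $W_v=\bigcup_{I\ni v}W_I^\circ$ for the locus $q_v=0$.

\begin{Proposition}\label{prop:W}
The charts make $(W,\lambda)$ a real analytic Weinstein manifold, whose core $\core$ is the union of the zero sections $Q_I$. If the closure of $L_\tau$ meets $W_I^\circ$, then $\tau\supset I$.
\end{Proposition}

\begin{proof}
\emph{The atlas.} The map \eqref{eq:glue} for $I$ is the composite of $\iota^m_{I,J}$ with the map \eqref{eq:glue} for $J$. It is thus enough to compare two choices $m,m'$ for the same $J$, near $W_J^\circ$. Where all $q_v\neq0$, the transition is the time-one Hamiltonian flow $g_J$ of
\[
h=\sum_{v\in J}\eta_v\langle m'_v-m_v,\bar p\rangle .
\]
By \eqref{eq:eta}, $h$ is analytic on $T^*Q_J$ and vanishes to third order along $W_J^\circ$. Hence $g_J$ is defined and analytic near $W^\circ_J$, and fixes $W_J^\circ$ pointwise. For $J'\subset J$, the identity $\iota^{m'}_{J,J'}g_J=g_{J'}\iota^m_{J,J'}$ holds on a dense set. By continuity it holds on the stratum indexed by $J'$, where $g_{J'}$ is the identity. So $g_J$ is the transition map on every stratum.

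\emph{Limits.} Suppose that a sequence in $T^*T$ converges to a point of $W_I^\circ$. Then
\[
\theta_v\to0\quad\text{and}\quad t_v\to\infty\quad(v\in I),\qquad p=\sum_{v\in I}t_v\psi_v+O(1).
\]
If $p$ also stays within bounded distance of a cone $\sigma\in\Sigma$, then $\sigma_I\subset\sigma$. Otherwise some linear function would be nonpositive on $\sigma$, nonnegative on $\sigma_I$, and positive on some $\psi_v$ with $v\in I$. Moreover, the condition $\theta_v\to0$ singles out $v$ among the vertices over its ray. This proves the last assertion. It also shows that two limits of one sequence lie in the same $W_I^\circ$, hence coincide. So $W$ is Hausdorff.

\emph{The flow.} Write $T^*Q_I=T^*\overline T_I\times T^*\CC^I$, with fibre coordinates $\zeta$ and $\xi$ on the two factors. The Liouville field is
\[
Z=\zeta\partial_\zeta+\tfrac32\xi\partial_\xi-\tfrac12q\partial_q .
\]
It is complete and preserves $\cU_I$. Its zeros are the compact manifolds $\overline T_I$, with stable manifold $Q_I$ and unstable manifold $W_I^\circ$. Thus every backward orbit converges. A forward orbit with an accumulation point in $\cU_I$ lies in $\cU_I$, and hence in $Q_I$. So the points which do not escape to infinity form the set $\core=\bigcup Q_I$. This set is compact, being the union of the images of the spaces $T_I\times[0,\infty]^I$ under the coordinates $(\theta,\ell_v)$.

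By Conley's criterion \cite[Chapter II]{Co}, $\core$ is a repeller, and its basin is $W$. A nonconstant orbit from $\overline T_J$ to $\overline T_I$ has $J\subsetneq I$, so the $\overline T_I$ form a Morse decomposition of $\core$. There is therefore a smooth exhausting function, constant on each $\overline T_I$ and strictly increasing along $Z$ elsewhere. Adding small cut-off multiples of $|\zeta|^2+|\xi|^2-|q|^2$ makes it a Morse--Bott function for which $Z$ is gradient-like.
\end{proof}

When all active faces have at most one element, $W$ is obtained from $T^*T$ by attaching handles with core $D^2\times T^{n-2}$, as in \cite{GL}.

\begin{Definition}
A face $\tau$ is \emph{admissible} if its set of centres $I$ is active and $\sigma_\tau\subset\chi_I^\perp$. Let $\LL\subset W$ be the closure of the union of the $L_\tau$ with $\tau$ admissible. It is closed and $Z$-invariant, and it contains $\core$. The stop $\Lambda$ is its boundary at infinity.
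\end{Definition}

We also need some auxiliary sets. For active $J$, let $\LL^J$ be the closure of the union of the $L_{\tau}$ with $\tau\supset J$ and $\sigma_\tau\subset\chi_J^\perp$. For other $J$, let $\LL^J=\emptyset$. Define open sets
\[
\Omega_v=W\setminus\bigcup_{\tau\not\ni v}\overline{L_\tau},\qquad
\Omega_{\tau,J}=\bigcap_{v\in\tau}\Omega_v\setminus\bigcup_{w\notin J}W_w\quad\text{for }(\tau,J)\in P .
\]
Then $\Omega_{\tau,\emptyset}\cap\LL_Y=\St(\tau)$, and $W_v\subset\Omega_v$ by Proposition~\ref{prop:W}.

\begin{Lemma}\label{lem:product}
For active $J$, the set $\LL^J\cap\Omega_{\tau,J}$ is homeomorphic to a product $\mathbb B\times\CC^J$, with $W_v$ given by the vanishing of the $v$-th coordinate. Locally, in a chart, it is the product of a semianalytic conic Lagrangian with the zero section of $T^*\CC^J$. The set $\LL$ is a semianalytic Lagrangian.
\end{Lemma}

\begin{proof}
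Let $\tau'\supset J$ with $\sigma_{\tau'}\subset\chi_J^\perp$. On $L_{\tau'}$ we have $\theta_v=0$ and $\langle\chi_v,p\rangle=0$ for $v\in J$. These say that the radial and angular components of $\xi_v$ vanish. The remaining conditions defining $L_{\tau'}$ are a polyhedral condition in $T^*\overline T_J$ and the inequalities $\ell_v>0$ for $v\in J$. The difference $\ell_v-t_v$ is a piecewise linear function of $\bar p$, so $\ell_v>0$ is an open condition which holds automatically near $q_v=0$.

This gives the local product structure. Every point of the set lies in some chart $\cU_J$, since we can choose $m$ with $t_v=\ell_v$ at that point. The projection to $T^*\overline T_J$, together with the coordinates $\ell_v^{-1/2}q_v/|q_v|$, gives the homeomorphism. Finally, near $W_J^\circ$ the set $\LL$ is a finite union of closures of such $L_{\tau'}$, by Proposition~\ref{prop:W}.
\end{proof}

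It remains to choose a polarization. At a point of $L_I\subset\core$, put $s_v=\min(\ell_v,1)$ and
\[
\cP=\Bigl\{\Bigl(u,\sum_{v\in I}a_v\psi_v\Bigr)\in M_\RR\oplus N_\RR:\ (1-s_v)a_v+s_v\langle u,\psi_v\rangle=0\text{ for }v\in I\Bigr\}.
\]
This is a continuous Lagrangian distribution along $\core\cap T^*T$. Near $W_J^\circ$ it contains $(\chi_v,0)$ and $(0,\psi_v)$ for $v\in J$, and these span the tangent space of $\CC^J$. So it is the direct sum of $T\CC^J$ and the distribution given by the same formula on $T^*\overline T_J$. Hence it extends continuously to $\core$.

We polarize $W\simeq\core$ by a Lagrangian complement of $\cP$. Scaling all $s_v$ to zero identifies this polarization with the fibre polarization on $T^*T$.

Let $\tw$ be the twist of $\msh$ by the gerbe $\prod_vc_v^{[W_v]}\in H^2(W,T^*T;\CC^\times)$. It equals $\msh$ on $T^*T$. We orient it so that it replaces local systems on a disk transverse to $W_v$ by local systems on the punctured disk whose monodromy is identified with $c_v$.

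\subsection{Homological mirror symmetry}
For $\sigma\in\Sigma$, let $\partial\sigma$ be the face formed by the boundary vertices of its rays, and put $\Omega_\sigma=\bigcap_{v\in\partial\sigma}\Omega_v$. Thus $\Omega_0=W$. For a subfan $\Sigma'\subset\Sigma$, put
\[
X'=X\setminus\bigcup_{\sigma\notin\Sigma'}D_\sigma,\qquad
\LL'=\LL\setminus\bigcup_{\sigma\notin\Sigma'}\Omega_\sigma,\qquad \Lambda'=\partial_\infty\LL' .
\]

\begin{Theorem}\label{thm:main}
Let $(X,D)$ be given by a binomial toric model.
\begin{enumerate}
\item There are equivalences $\tw_\LL(\Omega_\sigma)\cong\QCoh(D_\sigma)$ for $\sigma\in\Sigma$, coherently compatible with restriction. In particular $\tw_\LL(W)\cong\QCoh(X)$. For each subfan, this restricts to $\tw_{\LL'}(W)\cong\QCoh(X')$.
\item There is an equivalence $\tw(\Lambda)\cong\IndCoh(D)$. Restriction from $W$ corresponds to $F\mapsto i^!(F\otimes\omega_X)$, where $i\colon D\to X$ is the inclusion.
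\item Suppose that every $c_v$ is $\pm1$, and that each centre with $c_v=-1$ is disjoint from the centres over other rays. Then for a suitable stable polarization $\tw$ is untwisted, and for every subfan
\[
\cW(W,\Lambda')\cong\Coh(X'),
\]
with stop removal corresponding to restriction. In particular $\cW(W,\Lambda)\cong\Coh(X)$ and $\cW(W)\cong\Coh(X\setminus D)$.
\end{enumerate}
\end{Theorem}

If the $\chi_v$ are linearly independent, the torus action normalizes every $c_v$ to $1$, so (3) applies for all parameters.

We begin with an algebraic result, which replaces the pushout formula of \cite{GL} when the strict transform is kept.

\begin{Theorem}\label{thm:blowup}
The limit of \eqref{eq:oneray} over $P_\rho$ is $\QCoh(X_\rho)$, as a $\QCoh(\oX)$-module. The projection to the boundary vertex is restriction to the strict transform of $\oD_\rho$.
\end{Theorem}

\begin{proof}
Let $S$ be a smooth stack, $B\subset S$ a smooth divisor, and $Z_1,\dots,Z_r\subset B$ closed substacks. Let $\cG(Z_1,\dots,Z_r)$ be the category of the following data:
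\begin{itemize}
\item an object $A\in\QCoh(S)$ and a chain $A|_B=R_0\to R_1\to\dots\to R_r$ in $\QCoh(B)$;
\item objects $K_j\in\QCoh(Z_j)$, with isomorphisms from their pushforwards to the fibres of $R_{j-1}\to R_j$.
\end{itemize}
We prove two claims, each by a $\QCoh(S)$-linear functor $\Phi$.
\begin{itemize}
\item[(a)] For the $d$-th root stack $f\colon S'\to S$ along $B$, we have $\QCoh(S')\cong\cG(B,\dots,B)$, with $r=d-1$. Here $K_j=\phi_j$ and $R_{d-1}=\phi_d$.
\item[(b)] For the blowup $f\colon S'\to S$ along a smooth divisor $H\subset B$, we have $\QCoh(S')\cong\cG(H)$. Here $R_1$ is restriction to the strict transform $\widetilde B$.
\end{itemize}
By (a), the limit in the theorem is $\cG(H_{(\rho,1)},\dots,H_{(\rho,d_\rho-1)})$. Applying (b) repeatedly identifies this category with $\QCoh(X_\rho)$.

In both cases $\Phi$ will have $A=f_*F$, and $f^*$ and $f^!$ are fully faithful. Let $\cG_0\subset\cG$ be the subcategory where $A=0$. It suffices to check that:
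\begin{itemize}
\item[(i)] $\Phi f^*A$ is left orthogonal to $\cG_0$;
\item[(ii)] $\Phi f^!A$ is right orthogonal to $\cG_0$;
\item[(iii)] $\Phi\colon\ker f_*\to\cG_0$ is an equivalence.
\end{itemize}
Indeed, (i) and (ii) say that $\Phi$ preserves morphisms out of $f^*A$ and into $f^!A$. The cones of $f^*f_*F\to F$ and $F\to f^!f_*F$ lie in $\ker f_*$, so (iii) gives full faithfulness. The image then contains $\cG_0$ and its left orthogonal, so it is everything. Note that (i) holds as soon as all $K_j$ vanish on $f^*A$.

\emph{Proof of (a).} Let $\cD$ be the root divisor, and assume $d>1$. Set $R_j=f_*(F|_{(d-j)\cD})$, the pushforward being taken to $B$. Then $K_j=\phi_jF$ and $R_{d-1}=\phi_dF$. On $f^*A$ all $K_j$ vanish, which gives (i). On $f^!A=f^*A((d-1)\cD)$ only $\phi_1$ is nonzero. So $R_j=0$ for $j\geq1$, which gives (ii).

Statement (iii) is \'etale local, so let $S$ be affine and $B=\{x=0\}$. Then $\QCoh(S')$ is the category of modules over an algebra $\Gamma$: the $\cO_S$-linear path algebra of the cyclic quiver with $d$ vertices, with each cycle set equal to $x$. The functor $f_*$ is given by the idempotent $e$ of one vertex. Each of the $d^2$ matrix entries of $\Gamma$ is free of rank one, generated by the shortest path. It follows that $\Gamma e\otimes_{\cO_S}e\Gamma\to\Gamma$ is injective, with cokernel the path algebra over $\cO_B$ of the linear quiver on the other vertices. So $\ker f_*$ is the category of chains of $d-1$ objects of $\QCoh(B)$, given by the $f_*F(-(d-j)\cD)$. When $f_*F=0$, this chain is $R_1\to\dots\to R_{d-1}$ shifted by $[-1]$. This proves (iii).

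\emph{Proof of (b).} Let $b\colon E\to H$ be the exceptional divisor and $e\colon E\to S'$ its inclusion. We have $f^{-1}B=\widetilde B+E$ and an exact sequence
\[
0\to\cO_E(-\widetilde B)\to\cO_{\widetilde B+E}\to\cO_{\widetilde B}\to0 .
\]
Tensoring with $F$ and pushing forward to $B$ defines $\Phi$, with $R_1=F|_{\widetilde B}$ and $K_1=b_*(F(-\widetilde B)|_E)$. Both $\cO_E(E)$ and $\cO_E(-\widetilde B)$ have degree $-1$ on the fibres of $b$. So $K_1$ vanishes on $f^*A$, which gives (i).

For $f^!A=f^*A(E)$, the map $R_0\to R_1$ is $A|_B\to A|_B(H)$. When $A=\cO_S$, it follows that $K_1=\cO_H(H)[-1]$ is the $!$-restriction of $R_0$ to $H$, and that its map to $R_0$ is the counit. By linearity the same holds for every $A$. This is (ii).

Finally, by \cite{Or} the functor $K\mapsto e_*(b^*K(E))$ identifies $\QCoh(H)$ with $\ker f_*$. There is a natural triangle $b^*K[1]\to e^*e_*(b^*K(E))\to b^*K(E)$. Twist it by $-\widetilde B$ and apply $b_*$. The first term vanishes, so $K_1=K\otimes b_*\cO_E(E-\widetilde B)$. The last factor is a shifted line bundle, which proves (iii).
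\end{proof}

Let $P_\sigma=\{(\tau,J)\in P:\tau\supset\partial\sigma\}$. Tensoring with a dualizable module preserves limits. So Theorem~\ref{thm:blowup} and Lemma~\ref{lem:smooth} give
\begin{equation}\label{eq:Blim}
\QCoh(D_\sigma)\cong\lim_{P_\sigma}\cB,
\end{equation}
compatibly with restriction.

On the symplectic side, define a diagram on $P$ by
\[
\cA_{\tau,J}=\tw_{\LL^J}(\Omega_{\tau,J}).
\]
Its arrows are restrictions to smaller open sets, followed by the inclusions coming from $\LL^J\subset\LL^{J'}$ for $J'\subset J$.

\begin{Lemma}\label{lem:Alim}
We have $\tw_\LL(\Omega_\sigma)\cong\lim_{P_\sigma}\cA$, compatibly with restriction.
\end{Lemma}

\begin{proof}
Fix a ray. As $v$ runs over its vertices, the sets $\LL\cap\Omega_v$ are pairwise disjoint. Those with $v$ a centre, together with the complement of the corresponding $W_v$, cover $\LL$. Applying Mayer--Vietoris one ray at a time gives
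\[
\tw_\LL(\Omega_\sigma)=\lim_{P_\sigma}\tw_\LL(\Omega_{\tau,J}).
\]
Since $\LL\cap\Omega_{\tau,J}\subset\LL^J$, this is a full subcategory of $\lim_{P_\sigma}\cA$.

Conversely, take an object of $\lim_{P_\sigma}\cA$, and let $F$ be its component at $(\partial\sigma,\emptyset)$. Let $\tau\supset\partial\sigma$ be a face which is not admissible, with set of centres $I$. Then $\LL^I\cap\Omega_{\tau,I}$ is empty, so $\cA_{\tau,I}=0$ and $F$ vanishes on $\St(\tau)$. Thus $F$ is supported on $\LL$. Every other component agrees with $F$ away from the $W_v$. By Lemma~\ref{lem:product} and (M2), its support is the closure of its support away from the $W_v$. So it too is supported on $\LL$.
\end{proof}

To compare $\cA$ with $\cB$ we must account for higher coherences. Call a continuous functor $\QCoh(S)\to\QCoh(S')$ \emph{plain} if its kernel is a sheaf in degree zero. Sheaves have no negative Exts, so the space of natural transformations between two plain functors is discrete.

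\begin{Lemma}\label{lem:plain}
\textup{(a)} Consider precomposition with one of the functors $\phi$ of Section~\ref{sec:root}, or postcomposition with pushforward along a closed embedding. Each operation preserves and detects plainness, and is bijective on natural transformations between plain functors.

\textup{(b)} For smooth $S$, an endomorphism of the identity functor of $\QCoh(S)$ is determined by its restriction to sheaves pushed forward from a dense open substack.
\end{Lemma}

\begin{proof}
(a) On kernels, these operations are composites of closed pushforwards, pullbacks along $\mu_d$-gerbes, and twists by line bundles. All of these are $t$-exact, conservative, and fully faithful on hearts.

(b) The kernel $\Delta_*\cO_S$ is flat over the first factor. So it embeds in the pushforward of its restriction to a dense open substack.
\end{proof}

In particular every arrow of $\cB$ is plain.

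\begin{Proposition}\label{prop:match}
The diagrams $\cA$ and $\cB$ are equivalent.
\end{Proposition}

\begin{proof}
It suffices to identify the categories, and then to identify the arrows compatibly with composition. The higher coherences are automatic, because the spaces of transformations involved are discrete.

\emph{Step 1: $J=\emptyset$.} Theorem~\ref{thm:ccc} gives equivalences $\cA_{\tau,\emptyset}\cong\cB_{\tau,\emptyset}$, and isomorphisms between the arrows out of $(\emptyset,\emptyset)$. For $\tau\subset\tau'$, the two arrows $(\tau,\emptyset)\to(\tau',\emptyset)$ are thereby identified after precomposition with $\phi_\tau$. By Lemma~\ref{lem:plain}(a), this identification comes from a unique isomorphism between the arrows. Uniqueness makes these isomorphisms compatible with composition.

It follows that an object of $\cA_{\tau,\emptyset}$ vanishes on the stars of all vertices over a ray $\rho\not\subset\sigma_\tau$ exactly when its restriction to $\cD_\rho$ is zero. Equivalently, it is pushed forward from the complement of $\cD_\rho$.

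\emph{Step 2: monodromy.} If $\tau$ is not a face, $J$ is not active, or $\sigma_\tau\not\subset\chi_J^\perp$, then $\cA_{\tau,J}$ and $\cB_{\tau,J}$ are both zero. Otherwise put $\cA^\circ_{\tau,J}=\tw_{\LL^J}(\Omega_{\tau,\emptyset})$. By Step 1 this is $\QCoh(Y^\circ)$, where $Y^\circ\subset Y_{\tau,\emptyset}$ is the open substack on which the $z^{\chi_v}$, $v\in J$, are units.

By Lemma~\ref{lem:product} and (M2), the sheaf $\tw_{\LL^J}$ on $\mathbb B\times\CC^J$ is locally constant along $\CC^J$, so it is pulled back from $\mathbb B$. Taking sections over $\mathbb B\times(\CC^\times)^J$ gives
\begin{equation}\label{eq:BZ}
\cA^\circ_{\tau,J}\cong\Fun(B\ZZ^J,\cA_{\tau,J}),
\end{equation}
and restriction from $\cA_{\tau,J}$ equips an object with the trivial action. Let $u_v$, for $v\in J$, be the resulting automorphisms of the identity functor of $\cA^\circ_{\tau,J}$. They depend only on the disks of Lemma~\ref{lem:product}, so they are compatible with enlarging $\tau$ or $J$. We claim that
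\begin{equation}\label{eq:mon}
u_v=z^{\chi_v}/c_v .
\end{equation}

Split $T=T'\times G_v$. The part of $\LL_Y$ over cones in $\chi_v^\perp$ is a product with the zero section of $T^*G_v$. By (M2), microlocal sheaves supported there have a monodromy automorphism $\mathsf m_v$ along $G_v$, compatible with restriction. On local systems on $T$ it is $z^{\chi_v}$, by Theorem~\ref{thm:ccc}. By Lemma~\ref{lem:plain}(b) it is $z^{\chi_v}$ on all global sections. By Lemma~\ref{lem:plain}(a) it is then $z^{\chi_v}$ on $\cA^\circ_{\{v\},\{v\}}$.

Next we compare $\mathsf m_v$ with $u_v$ on objects supported on $L_v\subset Q_v$. Choose $m_v$ tangent to $T'$. Then near $L_v$ both $T^*T$ and $T^*Q_v$ split off the factor $T^*G_v$, and \eqref{eq:glue} is the identity on this factor. The polarization is standard on this factor throughout the homotopy used to define it, since $\cP$ always contains $(\chi_v,0)$. Where $\ell_v\ge1$ we have $\cP=TQ_v$. So by (M1), untwisted microlocal sheaves on this part of $Q_v$ are local systems, and $\mathsf m_v$ is their monodromy around $q_v=0$. Including the twist gives $u_v=\mathsf m_v/c_v$ on objects supported on $L_v$.

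By Step 1, these are the sheaves pushed forward from the open orbit. Lemma~\ref{lem:plain}(b) now proves \eqref{eq:mon} on $\cA^\circ_{\{v\},\{v\}}$. Lemma~\ref{lem:plain}(a) transfers it to $\cA^\circ_{\tau,\{v\}}$, which contains $\cA^\circ_{\tau,J}$.

\emph{Step 3: the handles.} By \eqref{eq:BZ}, the functor $\cA_{\tau,J}\to\QCoh(Y^\circ)$ is continuous and conservative, and its left adjoint takes coinvariants. It is therefore monadic, and the monad is the iterated cone of the maps $u_v-1$. By \eqref{eq:mon} and (T2), these form a regular sequence cutting out $Y_{\tau,J}$. So the monad has kernel $\mathcal K=\Delta_*\cO_{Y_{\tau,J}}$, and its unit is the surjection $\Delta_*\cO_{Y^\circ}\to\mathcal K$.

The convolution powers of $\mathcal K$ lie in degrees $\le0$, and the unit surjects onto their zeroth cohomology. Hence $\mathcal K$ has a unique algebra structure with this unit. The monad of pushforward from $Y_{\tau,J}$ has the same kernel and unit, so the two monads agree. We obtain $\cA_{\tau,J}\cong\cB_{\tau,J}$, together with an isomorphism between the two arrows $(\tau,J)\to(\tau,\emptyset)$.

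\emph{Step 4: the remaining arrows.} Follow an arrow $(\tau,J)\to(\tau',J')$ by the closed pushforward $(\tau',J')\to(\tau',\emptyset)$. The result is the composite
\[
(\tau,J)\to(\tau,\emptyset)\to(\tau',\emptyset),
\]
on which the two diagrams have already been identified. By Lemma~\ref{lem:plain}(a), this identification comes from a unique isomorphism between the original arrows. Compatibility with composition can be checked after the same pushforward, where it follows from Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The equivalences for the $\Omega_\sigma$ in (1) follow from \eqref{eq:Blim}, Lemma~\ref{lem:Alim} and Proposition~\ref{prop:match}. An object is supported on $\LL'$ exactly when it vanishes on $\Omega_\sigma$ for all $\sigma\notin\Sigma'$. This means that its restrictions to those $D_\sigma$ vanish, that is, that it is pushed forward from $X'$.

For (2), the sets $\Omega_\rho$ cover $\LL\setminus\core$, so $\tw(\Lambda)=\lim_{\sigma\neq0}\QCoh(D_\sigma)$. Each $D_\sigma$ is smooth. Tensoring with dualizing complexes therefore identifies this limit with $\lim_{\sigma\neq0}\IndCoh(D_\sigma)$, taken along $!$-restrictions. The latter is $\IndCoh(D)$ by descent for closed covers \cite{GR}.

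For (3), suppose $c_v=-1$. Then $v$ lies in no larger active face, so $W_v=W_{\{v\}}^\circ$ has trivial normal bundle. Compose the Pontryagin--Thom map $W\to S^2$ of $W_v$ with the generator of $\pi_2(U/O)=\ZZ/2$. By (M3), changing the stable polarization by this map twists $\msh$ by $(-1)^{[W_v]}$. After doing so for all such $v$, the sheaf $\tw$ is $\msh$ for the new stable polarization.

Theorem~\ref{thm:gps} applies by Proposition~\ref{prop:W} and Lemma~\ref{lem:product}. With (1) it gives
\[
\cW(W,\Lambda')^{\mathrm{op}}\cong\QCoh(X')^\omega=\Coh(X').
\]
Stop removal corresponds to the left adjoint of pushforward, which is restriction. Finally, the duality $\mathcal Hom(-,\cO)$ identifies $\Coh(X')$ with its opposite and commutes with restriction.
\end{proof}

\subsection{Cluster varieties}
A seed gives rays and centres with $c_v=-1$. When the $\chi_v$ are primitive, as the handle attachment of \cite{GL} requires, let $U$ and $U^\vee$ be the truncated cluster variety and its mirror. Proposition~\ref{prop:exist} and Theorem~\ref{thm:main}(3) give the following.

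\begin{Corollary}\label{cor:seeds}
\textup{(a)} For every such seed, $U$ has a smooth projective log Calabi--Yau compactification $X$, possibly an orbifold, and $U^\vee$ has a stop $\Lambda$, such that $\Coh(X)\cong\cW(U^\vee,\Lambda)$. Removing the stop gives $\Coh(U)\cong\cW(U^\vee)$.

\textup{(b)} For any fan and centres satisfying \textup{(T1)}, let $\mathcal X$ be the total space of the family of blowups over the torus of parameters $c_v$. Then $\Coh(\mathcal X)\cong\cW(W,\Lambda)$ for a stopped Weinstein manifold of real dimension $2\dim\mathcal X$.
\end{Corollary}

\end{document}
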